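\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathbf L}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Simplicial volume and amenable normal subgroups]
{Simplicial volume and amenable normal subgroups: A signature approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed aspherical manifold whose fundamental group $\Gamma$ has a nontrivial amenable normal subgroup $A$ has zero simplicial volume, provided that $\Q A$ has no zero divisors and $\Gamma/A$ satisfies the Farrell--Jones conjecture in $L$-theory. This reduces a question of L\"uck to two standard conjectures. Under similar hypotheses, we prove that a map of nonzero degree between aspherical manifolds is either injective on fundamental groups or has a kernel with an infinite $L^2$ Betti number. Both results come from a vanishing theorem for higher signatures which requires no spectral gap.
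\end{abstract}

\maketitle

\section*{Introduction}

Cheeger and Gromov \cite{CG} proved that a group with an infinite amenable normal subgroup has vanishing $L^2$ Betti numbers. L\"uck asked whether the simplicial volume behaves in the same way. Recall that the {\em simplicial volume} $\|M\|$ of a closed oriented $n$-manifold $M$ is the $\ell^1$ seminorm of its fundamental class in $H_n(M;\R)$.

\vspace{.15in}
\noindent{\bf Question} (\cite[Question 14.39]{Lu}). {\em Let $M$ be a closed oriented aspherical manifold whose fundamental group $\Gamma$ has a nontrivial amenable normal subgroup $A$. Is $\|M\|=0$?}
\vspace{.15in}

The answer is known to be positive if $A$ comes from a smooth circle action \cite{Ya} or from a fibration \cite[Exercise 14.15]{Lu}. Neofytidis \cite{Ne} treated certain groups presentable by products. Bucher, Connell and Lafont \cite{BCL} gave a positive answer under cohomological conditions on $A$ and $\Gamma/A$, and for a class of affine manifolds. Further cases are due to Casali and Moraschini \cite{CM}. The question is listed as open in \cite{CM} and in \cite[Section 8]{KKL}.

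The cohomological approach seeks to show that $\Gamma/A$ has smaller dimension than $M$. In this paper we show instead that the image of the fundamental class in $\Gamma/A$ is detected by a signature, and that amenability makes this signature vanish. We need no bound on the dimension of $\Gamma/A$, and $A$ need not be elementary amenable or finitely generated.

We call $G$ a {\em Farrell--Jones group} if it satisfies the $L$-theoretic Farrell--Jones conjecture for every coefficient ring with involution (see section 1). Examples are
\begin{itemize}
\item[(1)] hyperbolic groups and CAT(0) groups \cite{BL};
\item[(2)] virtually solvable groups \cite{We};
\item[(3)] lattices in virtually connected Lie groups \cite{KLR};
\item[(4)] mapping class groups \cite{BB};
\item[(5)] all groups obtained from these by taking subgroups, finite products and directed colimits.
\end{itemize}

A subgroup $B$ of $A$ is {\em ascendant} if it is joined to $A$ by a well ordered increasing chain of subgroups, each normal in the next, with unions taken at limit ordinals. In particular $A$ is ascendant in itself. Manifolds are connected and need only be topological. Our first result is

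\begin{theorem}\label{thm:A}
Let $M$ be a closed oriented aspherical manifold, and let $A$ be an amenable normal subgroup of $\Gamma=\pi_1(M)$ such that $\Gamma/A$ is a Farrell--Jones group. Suppose that $A$ has a nontrivial ascendant subgroup $B$ such that either
\begin{itemize}
\item[a)] $\Q B$ has no zero divisors, or
\item[b)] $B$ is of type $FP_\infty$ over $\Q$.
\end{itemize}
Then $[M]$ maps to zero in $H_*(\Gamma/A;\Q)$, and $\|M\|=0$.
\end{theorem}

\noindent{\bf Remarks.} Since $\Gamma$ is torsion-free, the zero divisor conjecture predicts that a) always holds, with $B=A$ when $A\neq1$. Thus a counterexample to L\"uck's question would disprove either the Farrell--Jones conjecture or the zero divisor conjecture over $\Q$ for amenable groups. Condition a) is known for torsion-free elementary amenable groups \cite{KLM} and for all left-orderable groups. We do not answer the question unconditionally. Section 4 explains where the argument stops.

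\vspace{.1in}

We deduce Theorem \ref{thm:A} from a statement which does not require amenability. Let $\U(A)$ be the algebra of operators affiliated to the von Neumann algebra of a group $A$, and let $\mathcal L(M)$ be the total Hirzebruch class of $M$. We say that a group $B$ satisfies the {\em Atiyah condition} if, for some integer $m\geq1$, the von Neumann rank of every matrix over $\Q B$ lies in $\frac1m\Z$. This condition passes to subgroups. It holds for locally indicable groups \cite{JL} and for virtually cocompact special groups \cite{Sc}.

\begin{theorem}\label{thm:B}
Let $\Gamma\to\widehat M\to M$ be a Galois covering of a closed oriented manifold. Let $\varphi:\Gamma\to G$ be a homomorphism to a Farrell--Jones group, with kernel $A$, and let $u:M\to BG$ be the induced map.
\begin{itemize}
\item[a)] If the complex $C_*(\widehat M)\otimes_{\Z A}\U(A)$ has zero homology, then
$$
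u_*(\mathcal L(M)\cap[M])=0\quad\text{in }H_*(BG;\Q).
$$
In particular $u_*[M]=0$ rationally.
\item[b)] The hypothesis of a) holds if $\widehat M$ is contractible and $A$ has an ascendant subgroup $B$ of one of the following kinds.
\begin{itemize}
\item[(i)] $B$ is nontrivial and amenable, and $\Q B$ has no zero divisors.
\item[(ii)] $B$ is of type $FP_\infty$ over $\Q$, and its $L^2$ Betti numbers vanish.
\item[(iii)] $B$ satisfies the Atiyah condition, and its $L^2$ Betti numbers vanish.
\end{itemize}
\end{itemize}
\end{theorem}

There are two close predecessors. Browder and Hsiang \cite{BH} proved a vanishing theorem for higher signatures in the presence of a circle action. The strong Novikov conjecture gives such a theorem when the Laplacian on forms on the covering space is invertible; see Lott \cite{Lo}. In Theorem \ref{thm:B} there is no action of a connected group, and zero may lie in the spectrum.

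A map of nonzero degree between closed aspherical surfaces is either injective on fundamental groups or has a free kernel of infinite rank. The next theorem is a version of this fact in every dimension.

\begin{theorem}\label{thm:C}
Let $f:M\to N$ be a map of nonzero degree between closed oriented aspherical $n$-manifolds, and let $K$ be the kernel of $\pi_1(f)$. Suppose that $\pi_1(N)$ is a Farrell--Jones group and that $K$ satisfies the Atiyah condition. Then either $K$ is trivial, or $b_j^{(2)}(K)=\infty$ for some $j$.
\end{theorem}

Section 1 collects the facts about affiliated operators and assembly maps that we use. In section 2 we prove that certain homology modules with coefficients in $\U(A)$ are zero, and we establish the signature formula on which the paper rests. The use of the $L$-theory of affiliated operators goes back to Cochran, Orr and Teichner \cite{COT} and to L\"uck and Schick \cite{LS}. We also embed the covering group in an acyclic group, a device which Chang and Weinberger \cite{CW} applied to rho invariants. Section 3 contains the proofs of the three theorems and an example. Section 4 gives some consequences.

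\section{Affiliated operators and assembly maps}

Let $\Lambda$ be a discrete group and write $\U=\U(\Lambda)$. This is a $*$-algebra containing the group von Neumann algebra $\mathcal N(\Lambda)$, and hence $\C\Lambda$. We use the following properties; see \cite[Chapter 8]{Lu}.

\begin{itemize}
\item[(U1)] $\U$ is von Neumann regular. Thus every $\U$-module is flat, and kernels, images and cokernels of maps between finitely generated projective modules are finitely generated projective.
\item[(U2)] An element of $\mathcal N(\Lambda)$ which is injective on $\ell^2\Lambda$ is invertible in $\U$. If $\sum_{i=1}^k x_i^*x_i=0$ in $\U$, then every $x_i$ is zero.
\item[(U3)] There is an additive dimension function $\dim$ on $\U$-modules, with values in $[0,\infty]$ and with $\dim\U=1$. A finitely generated projective module of dimension zero is zero. The von Neumann rank $\rk$ of a matrix is the dimension of its image, and
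$$
b_j^{(2)}(\Lambda)=\dim H_j(\Lambda;\U).
$$
\item[(U4)] An inclusion $A\subset\Lambda$ induces an inclusion of $*$-algebras $\U(A)\subset\U(\Lambda)$.
\end{itemize}

By (U1) and (U4), any complex $C_*$ of right $\Z A$-modules satisfies
\begin{equation}\label{flat}
H_j\big(C_*\otimes_{\Z A}\U(\Lambda)\big)\cong
H_j\big(C_*\otimes_{\Z A}\U(A)\big)\otimes_{\U(A)}\U(\Lambda).
\end{equation}

We turn to $L$-theory, for which we refer to \cite{Ra} and \cite{LR}. All rings with involution below are $\R$-algebras, so quadratic and symmetric $L$-groups agree. We write $L_n(R)$ for the groups with decoration $\langle-\infty\rangle$, and $\LL(R)$ for the corresponding spectrum. The involution on $R[G]$ is $(rg)^*=r^*g^{-1}$.

\begin{itemize}
\item[(L1)] The groups $L_n(R)$ are naturally $4$-periodic. After inverting $2$, the group $L_0(R)$ is the Witt group of nonsingular Hermitian forms on finitely generated free modules. The group $L_0(\R)$ is infinite cyclic, generated by $\langle1\rangle$, and $L_n(\R)=0$ unless $4\mid n$.
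\item[(L2)] There are assembly maps
$$
\alpha_R:H_n(BG;\LL(R))\longrightarrow L_n(R[G]),
$$
natural in $R$ and in $G$. The map $\alpha_R$ factors as
\begin{multline*}
H_n^G(EG;\LL_R)\to H_n^G(E_{\mathcal{FIN}}G;\LL_R)\\
\to H_n^G(E_{\mathcal{VC}}G;\LL_R)\to L_n(R[G]),
\end{multline*}
where $\mathcal{FIN}$ and $\mathcal{VC}$ are the families of finite and of virtually cyclic subgroups. The second arrow is bijective after inverting $2$ \cite[Section 2.2]{LR}. The Farrell--Jones conjecture asserts that the third arrow is bijective. The different constructions of assembly are compared in \cite{HP}.
\item[(L3)] A closed oriented $n$-manifold $M$ has a fundamental class $[M]_\LL\in H_n(M;\LL(\R))$. Its image in
$$
H_n(M;\LL(\R))\otimes\Q=\bigoplus_kH_{n-4k}(M;\Q)
$$
is $\mathcal L(M)\cap[M]$. For any map $u:M\to BG$, the element $\alpha_\R(u_*[M]_\LL)$ is the symmetric signature $\sigma(M,u)\in L_n(\R G)$ \cite[Section 16]{Ra}.
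\item[(L4)] The symmetric signature $\sigma(M,u)$ is the cobordism class of a Poincar\'e structure on a finite free complex $C_*$ which is chain equivalent to the real chain complex of the $G$-covering defined by $u$. If $\rho:\R G\to R$ is a homomorphism of rings with involution and $C_*\otimes_\rho R$ is contractible, then $\rho_*\sigma(M,u)=0$.
\end{itemize}

We use the Farrell--Jones hypothesis only through the following standard consequence.

\begin{lemma}\label{inj}
If $G$ is a Farrell--Jones group, then $\alpha_R\otimes\Q$ is injective.
\end{lemma}

\begin{proof}
It is enough to treat the first arrow in (L2). The augmentations $R[H]\to R$ give a natural map
$$
H_n^G(X;\LL_R)\longrightarrow H_n(G\backslash X;\LL(R)),
$$
which is an isomorphism for $X=EG$. The map $BG\to G\backslash E_{\mathcal{FIN}}G$ is a rational homology equivalence, because the stabilizers are finite. So the first arrow, followed by the augmentation, is rationally bijective.
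\end{proof}

\section{Acyclicity and the signature formula}

We call a group $A$ {\em strongly $L^2$ acyclic} if
$$
H_j(A;\U(A))=0\qquad\text{for all }j\geq0.
$$
This is more than the vanishing of the $L^2$ Betti numbers, since a nonzero $\U(A)$-module can have dimension zero. We need the stronger property because it produces an actual chain contraction.

Amenability enters through the first lemma. Its proof combines two known counts on F{\o}lner sets, due to Elek \cite{El} and Tamari \cite{Ta}.

\begin{lemma}\label{folner}
Let $B$ be a nontrivial amenable group such that $\Q B$ has no zero divisors. Then $B$ is strongly $L^2$ acyclic.
\end{lemma}

\begin{proof}
Let $0\ne x\in\Q B$ have support $S$. Let $P$ be the orthogonal projection onto $V=\{\xi\in\ell^2B:x\xi=0\}$. It commutes with right translations, so its diagonal entries are all equal to some $\tau\geq0$.

For a finite set $F\subset B$, let $1_F$ denote restriction to $F$. Let $\partial F$ be the set of $g$ such that $S^{-1}g$ meets both $F$ and its complement. If $\xi\in V$, then $x(1_F\xi)$ is supported in $\partial F$. Multiplication by $x$ is injective on $\Q B$, and hence on $\C B$. Therefore $1_FV$ has complex dimension at most $|\partial F|$, and
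$$
\tau|F|=\operatorname{tr}(1_FP1_F)\leq\operatorname{rank}(1_FP)\leq|\partial F|.
$$
Letting $F$ run through F{\o}lner sets gives $\tau=0$, so $V=0$. By (U2), $x$ is invertible in $\U(B)$.

Next let $x,y\in\Q B$ be nonzero and supported in a finite set $S$. Choose $F$ with $|SF|<2|F|$. The linear map
$$
\Q^F\oplus\Q^F\longrightarrow\Q^{SF},\qquad(a,b)\longmapsto xa-yb,
$$
has a nonzero kernel. This is the right Ore condition, and the left one follows by applying the involution. Hence $\Q B$ has a skew field of fractions $D$, which is flat over $\Q B$. By the previous paragraph, $D$ embeds in $\U(B)$.

Flatness gives $H_j(B;D)=0$ for $j>0$. Also $H_0(B;D)=0$, since $1-b$ is invertible in $D$ for $b\neq1$. Finally
$$
H_j(B;\U(B))=H_j(B;D)\otimes_D\U(B)=0.\qedhere
$$
\end{proof}

\begin{lemma}\label{projective}
Suppose that $B$ is of type $FP_\infty$ over $\Q$, or that $B$ satisfies the Atiyah condition and $b_j^{(2)}(B)<\infty$. Then $H_j(B;\U(B))$ is finitely generated projective. In particular, it is zero if $b_j^{(2)}(B)=0$.
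\end{lemma}

\begin{proof}
In the first case, apply (U1) to a resolution by finitely generated free modules.

In the second case, tensor the bar resolution with $\U(B)$. The result is the directed union of its subcomplexes $C^\alpha$ spanned by finitely many basis elements. For $\alpha\le\beta$, let $I_{\alpha\beta}$ be the image of $H_j(C^\alpha)$ in $H_j(C^\beta)$. It is finitely generated projective by (U1). If $p:C_j^\beta\to C_j^\beta/C_j^\alpha$ is the projection, then
$$
\dim I_{\alpha\beta}=\dim\ker d_j^\alpha-\rk d_{j+1}^\beta+\rk(p\,d_{j+1}^\beta).
$$
The three maps are given by matrices over $\Q B$, so this number lies in $\frac1m\Z$.

Fix $\alpha$, and choose $\beta$ for which it is least. For $\gamma\geq\beta$, the kernel of the surjection $I_{\alpha\beta}\to I_{\alpha\gamma}$ is finitely generated projective of dimension zero, and hence zero. So the image $I_\alpha$ of $H_j(C^\alpha)$ in $H_j(B;\U(B))$ is isomorphic to $I_{\alpha\beta}$.

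The numbers $\dim I_\alpha$ lie in $\frac1m\Z$ and are at most $b_j^{(2)}(B)$. Choose $\alpha$ for which $\dim I_\alpha$ is greatest. For $\alpha'\geq\alpha$, the quotient $I_{\alpha'}/I_\alpha$ is finitely generated projective of dimension zero, and hence zero. Therefore $H_j(B;\U(B))=I_\alpha$. The last assertion follows from (U3).
\end{proof}

\begin{lemma}\label{ascend}
If $A$ has a strongly $L^2$ acyclic ascendant subgroup $B$, then $A$ is strongly $L^2$ acyclic.
\end{lemma}

\begin{proof}
Let $(B_\lambda)$ be a chain from $B$ to $A$. We show by transfinite induction that $H_*(B_\lambda;\U(A))=0$. For $B_0=B$ this follows from \eqref{flat}. The passage from $B_\lambda$ to $B_{\lambda+1}$ is the Hochschild--Serre spectral sequence. At limit ordinals, we use that group homology commutes with directed unions.
\end{proof}

We now come to signatures. The next lemma says that extending coefficients from $\R$ to an algebra of affiliated operators loses no rational information. This is where positivity is used.

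\begin{lemma}\label{faithful}
Let $\U=\U(\Lambda)$ and let $e:\R\to\U$ be the inclusion. For every CW complex $X$, the map
$$
e_*:H_n(X;\LL(\R))\otimes\Q\longrightarrow H_n(X;\LL(\U))\otimes\Q
$$
is injective.
\end{lemma}

\begin{proof}
For any spectrum $E$ one has
$$
H_n(X;E)\otimes\Q=\bigoplus_qH_{n-q}(X;\Q)\otimes\pi_q(E),
$$
naturally in $E$. By (L1), it is therefore enough to show that $\langle1\rangle$ has infinite order in the Witt group of $\U$.

Suppose that
$$
\langle1\rangle^k\oplus H^a\cong H^b,
$$
where $H\cong\langle1\rangle\oplus\langle-1\rangle$ is the hyperbolic plane. Comparing dimensions gives $k+2a=2b$. The left side contains a submodule $P\cong\U^{k+a}$ on which the form is $\sum x_i^*y_i$. The right side contains a submodule $W\cong\U^b$ on which the form is zero. By (U2), $P\cap W=0$, so $k+a+b\leq2b$ by (U3). Together with $b=a+k/2$, this gives $k=0$.
\end{proof}

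Now let $\Gamma\to\widehat M\to M$, $\varphi:\Gamma\to G$ and $u:M\to BG$ be as in Theorem \ref{thm:B}, except that $G$ may be any group. Put $n=\dim M$, and let $v:M\to B\Gamma$ classify the covering.

Every group embeds in a group with the integral homology of a point \cite{BDH}. Fix such an embedding $\iota:\Gamma\to\Lambda$, and put $\U=\U(\Lambda)$. Define a homomorphism of rings with involution by
\begin{equation}\label{rho}
\rho:\R\Gamma\longrightarrow\U[G],\qquad\rho(\gamma)=\iota(\gamma)\,\varphi(\gamma).
\end{equation}
Here $\U[G]$ is the ordinary group ring, in which $\U$ commutes with $G$.

\begin{proposition}[Signature formula]\label{formula}
Let $A=\ker\varphi$.
\begin{itemize}
\item[a)] In $L_n(\U[G])$ one has
$$
\rho_*\sigma(M,v)=\alpha_\U\big(e_*u_*[M]_\LL\big).
$$
\item[b)] As a complex of right $\U$-modules, $C_*(\widehat M)\otimes_\rho\U[G]$ is a direct sum of copies of $C_*(\widehat M)\otimes_{\Z A}\U$, one for each coset in $\varphi(\Gamma)\backslash G$.
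\end{itemize}
\end{proposition}

\begin{proof}
a) Let $w:M\to B(\Lambda\times G)$ be induced by $(\iota,\varphi)$. Let $i:G\to\Lambda\times G$ be the inclusion and $q:\Lambda\times G\to G$ the projection.

Since $\Lambda$ is acyclic, $Bq$ is an integral homology equivalence. It is therefore a stable equivalence, and induces an isomorphism on $H_n(-;\LL(\R))$. Both $w_*[M]_\LL$ and $i_*u_*[M]_\LL$ are sent by $q_*$ to $u_*[M]_\LL$, so they are equal. By (L2) and (L3),
$$
(\iota,\varphi)_*\sigma(M,v)=\sigma(M,w)=i_*\alpha_\R(u_*[M]_\LL)
$$
in $L_n(\R[\Lambda\times G])$.

Apply the inclusion $\R[\Lambda\times G]=(\R\Lambda)[G]\subset\U[G]$. Its composite with $(\iota,\varphi)$ is $\rho$. Its composite with $i$ is the change of coefficients $\R[G]\to\U[G]$. The formula follows from the naturality of assembly in the coefficient ring.

b) The group $\Gamma$ acts on $\U[G]=\bigoplus_{g\in G}\U g$ by
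$$
\gamma\cdot(xg)=\iota(\gamma)x\,\varphi(\gamma)g.
$$
It permutes the summands, and the stabilizer of each summand is $A$, acting by left multiplication through $\iota$. Hence $\U[G]$ is a direct sum of copies of $\Z\Gamma\otimes_{\Z A}\U$, one for each orbit. This identification is right $\U$-linear. Tensoring with $C_*(\widehat M)$ proves b).
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
a) We keep the notation of Proposition \ref{formula}. By hypothesis and \eqref{flat}, the complex $C_*(\widehat M)\otimes_{\Z A}\U$ has zero homology. By Proposition \ref{formula} b), so does $C_*(\widehat M)\otimes_\rho\U[G]$. The latter is chain equivalent to a finite complex of free $\U[G]$-modules, and is therefore contractible.

By (L4) and Proposition \ref{formula} a),
$$
\alpha_\U\big(e_*u_*[M]_\LL\big)=\rho_*\sigma(M,v)=0.
$$
Lemmas \ref{inj} and \ref{faithful} show that $u_*[M]_\LL$ vanishes rationally. By (L3), this says that $u_*(\mathcal L(M)\cap[M])=0$. The component of degree $n$ is $u_*[M]$.

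b) If $\widehat M$ is contractible, then the homology of $C_*(\widehat M)\otimes_{\Z A}\U(A)$ is $H_*(A;\U(A))$. The group $B$ is strongly $L^2$ acyclic, by Lemma \ref{folner} in case (i) and by Lemma \ref{projective} in cases (ii) and (iii). Lemma \ref{ascend} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The group $B$ is amenable. It is infinite, because $\Gamma$ is torsion-free. So its $L^2$ Betti numbers vanish \cite{CG}, and it is of kind (i) or (ii) in Theorem \ref{thm:B}. Applying that theorem to the universal covering and to the projection $\varphi:\Gamma\to\Gamma/A$ gives $\varphi_*[M]=0$ rationally.

Gromov's mapping theorem \cite[Section 3.1]{Gr}, \cite{Iv} states that an epimorphism with amenable kernel induces an isometric isomorphism on bounded cohomology. By duality, it preserves the $\ell^1$ seminorm on real homology. Hence
$$
\|M\|=\|\varphi_*[M]\|_1=0.\qedhere
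$$
\end{proof}

The following example shows that Theorem \ref{thm:A} fails without asphericity, even when $A$ is a direct factor isomorphic to $\Z$.

\vspace{.15in}
\noindent{\bf Example.} Let $N$ be a closed oriented hyperbolic manifold of dimension $n\geq4$, and let $g_1,\dots,g_r$ generate $G=\pi_1(N)$. The manifold $N\#(S^1\times S^{n-1})$ has fundamental group $G*\langle t\rangle$ and maps to $N$ with degree one. The commutators $[g_i,t]$ are represented by disjoint embedded circles with trivial normal bundles, whose images in $N$ are null-homotopic. Surgery on these circles gives a manifold $M$ with $\pi_1(M)=G\times\Z$ and a map $M\to N$ of degree one. Thus $\|M\|\geq\|N\|>0$, although $A=\Z$ satisfies all the group theoretic hypotheses.\qed
\vspace{.15in}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The image of $\pi_1(f)$ has finite index. Let $G$ denote this image, and let $\varphi:\Gamma=\pi_1(M)\to G$ be the induced surjection. Then $G$ is the fundamental group of a closed oriented aspherical $n$-manifold.

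Suppose that $K\neq1$ and that all $b_j^{(2)}(K)$ are finite. We will show that $K$ is strongly $L^2$ acyclic. Theorem \ref{thm:B} a), applied to $\Gamma\to\pi_1(N)$, then gives $\deg f=0$, a contradiction.

Define $\U$ and $\rho$ as in \eqref{rho}. Put
$$
R=\U[G],\qquad C=C_*(\widetilde M)\otimes_\rho R,\qquad H_j=H_j(C).
$$
By Proposition \ref{formula} b) and \eqref{flat},
\begin{equation}\label{Hj}
H_j\cong H_j(K;\U(K))\otimes_{\U(K)}\U
\end{equation}
as $\U$-modules. By Lemma \ref{projective}, the $R$-module $H_j$ is finitely generated projective over $\U$.

Let $P_*$ be a free $\Z G$-resolution of $\Z$. Then $H_j\otimes_\Z P_*$, with the diagonal action of $G$, is a projective $R$-resolution of $H_j$. Hence
$$
\Ext_R^p(H_j,R)=H^p\big(G;\Hom_\U(H_j,R)\big).
$$
As $H_j$ is finitely generated over $\U$, we have
$$
\Hom_\U(H_j,R)=\Hom_\U(H_j,\U)\otimes_\Z\Z G
$$
with the diagonal action. This $G$-module is induced from the trivial subgroup. Poincar\'e duality for $G$ now gives
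$$
\Ext_R^p(H_j,R)\cong
\begin{cases}
\Hom_\U(H_j,\U)&\text{if }p=n,\\
0&\text{if }p\neq n.
\end{cases}
$$
The universal coefficient spectral sequence therefore collapses, and
$$
\Hom_\U(H_j,\U)\cong H^{n+j}\big(\Hom_R(C,R)\big).
$$
The right side is a cohomology group of the $n$-manifold $M$ with local coefficients, so it is zero for $j>0$. Since $H_j$ is projective, $H_j=0$ for $j>0$. A projective $\U(K)$-module embeds in its extension to $\U$, so \eqref{Hj} gives $H_j(K;\U(K))=0$ for $j>0$.

Finally, $K$ contains an element $a$ of infinite order. The operator $1-a$ is injective on $\ell^2K$, and hence invertible in $\U(K)$. Therefore $H_0(K;\U(K))=0$ as well.
\end{proof}

\section{Further results on characteristic classes and degrees}

The proof of Theorem \ref{thm:A} applies to every component of $\mathcal L(M)\cap[M]$.

\begin{cor}
Under the hypotheses of Theorem \ref{thm:A}, each class $\mathcal L_k(M)\cap[M]$ has $\ell^1$ seminorm zero. Equivalently,
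$$
\langle\mathcal L(M)\cup c,[M]\rangle=0
$$
for every class $c\in H^*(M;\R)$ which has a bounded representative.
\end{cor}

\begin{proof}
These classes map to zero in $H_*(\Gamma/A;\R)$ by Theorem \ref{thm:B}, and this map preserves the seminorm. The second statement is the dual form of the first.
\end{proof}

The vanishing of $\|M\|$ implies that $M$ has no map of nonzero degree to a negatively curved manifold. We can prove this consequence with no hypothesis on $\Gamma/A$, and for a wider class of targets.

\begin{cor}
Let $M$ be a closed oriented aspherical $n$-manifold, $n\geq2$. Suppose that $\pi_1(M)$ has a nontrivial amenable normal subgroup $A$ such that either $\Q A$ has no zero divisors or $A$ is of type $FP_\infty$ over $\Q$. Let $N$ be a closed oriented aspherical $n$-manifold such that either
\begin{itemize}
\item[a)] $\pi_1(N)$ is hyperbolic, or
\item[b)] $N$ has a metric of nonpositive sectional curvature, and its universal covering has no Euclidean de Rham factor.
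\end{itemize}
Then every map $f:M\to N$ has degree zero.
\end{cor}

\begin{proof}
In both cases $\pi_1(N)$ is a Farrell--Jones group \cite{BL}. Moreover, no subgroup of finite index in $\pi_1(N)$ has a nontrivial amenable normal subgroup. In case a), this is a standard property of torsion-free nonelementary hyperbolic groups. In case b), amenable subgroups are finitely generated and virtually abelian \cite{An}, and a nontrivial normal abelian subgroup would produce a Euclidean factor \cite{Eb}.

Suppose that $\deg f\neq0$. Then the image of $\pi_1(f)$ has finite index, so $A$ lies in the kernel of $\pi_1(f)$. It is normal there, and it is of kind (i) or (ii) in Theorem \ref{thm:B}. That theorem gives $f_*[M]=0$ in $H_n(N;\Q)$, a contradiction.
\end{proof}

\begin{remark}
For an arbitrary infinite amenable group $A$, the theorem of Cheeger and Gromov says only that the modules $H_j(A;\U(A))$ have dimension zero. They need not vanish. For instance, let $A$ be infinite and locally finite, and let $p_F$ denote the averaging projection of a finite subgroup $F$. Then $H_0(A;\U(A))$ is the quotient of $\U(A)$ by the directed union of the proper right ideals $(1-p_F)\U(A)$, and so is nonzero.

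Conditions a) and b) of Theorem \ref{thm:A} serve only to exclude nonzero homology of dimension zero. The hypothesis on $\Gamma/A$ serves only to make $\alpha_\U$ rationally injective.
\end{remark}

A positive answer to the following question would remove conditions a) and b), leaving only the requirement $A\neq1$. L\"uck's question would then follow from the Farrell--Jones conjecture alone.

\vspace{.1in}
\noindent{\bf Question.} Is every nontrivial amenable group of finite cohomological dimension over $\Z$ strongly $L^2$ acyclic?

\end{document}
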